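\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{ghrproblem}{The Gr\"unbaum--Hadwiger--Ramos problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\RP}{\mathbb{R}\mathrm{P}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\Sk}{\mathfrak{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dig}{dig}

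\begin{document}

\title[The second-order term in the Gr\"unbaum--Hadwiger--Ramos problem]
{The second-order term in the Gr\"unbaum--Hadwiger--Ramos hyperplane mass partition problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Delta(j,k)$ be the least dimension in which any $j$ masses can be divided into $2^k$ equal parts by $k$ hyperplanes. Ramos (1996) conjectured that $\Delta(j,k)=\lceil\frac{2^k-1}{k}j\rceil$. Sober\'on (2026) and Frick (2026) found cases in which at least one more dimension is needed.

We determine the error in the Ramos conjecture asymptotically, for every fixed $k\ge2$ and almost all~$j$:
\[
\Delta(j,k)=\tfrac{2^k-1}{k}\,(j+2\lambda)+o(\log j).
\]
Here $\lambda$ is the $2$-adic valuation of the nearly central coefficients of an explicit polynomial, and it has order $\log j$. In particular, $\Delta(j,3)=\frac73j+(\frac{14}3+o(1))\log_2j$ for almost all~$j$.
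\end{abstract}

\maketitle

\section{Introduction and statement of main results}

Gr\"unbaum \cite{Gru} asked in 1960 whether $d$ hyperplanes always suffice to divide a mass in $\R^d$ into $2^d$ equal parts. They do for $d\le3$ by Hadwiger \cite{Had}. They do not for $d\ge5$ by Avis \cite{Avis}, nor for $d=4$ by recent work of Sober\'on \cite{Sob}. The question for several masses is due to Ramos \cite{Ram}.

\begin{ghrproblem}
Find the least dimension $d=\Delta(j,k)$ in which any $j$ masses have a common equipartition by $k$ affine hyperplanes.
\end{ghrproblem}

Throughout, $k\ge2$ is fixed and
\[
D=2^k-1,\qquad \kappa=D/k .
\]
Ramos proved $\Delta(j,k)\ge\kappa j$ and conjectured that $\Delta(j,k)=\lceil\kappa j\rceil$. The conjecture is now known to be false \cite{Sob,Fri}. In this paper we find the term that it misses.

This term is arithmetic. Consider the integer polynomial of degree $D$
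\[
P=\prod_{\emptyset\ne S\subseteq\{1,\dots,k\}}\ell_S,\qquad \ell_S=\sum_{i\in S}x_i .
\]
In each monomial of $P^M$ the exponents have average $\kappa M$. Let $2^{\lambda_k(M)}$ be the largest power of $2$ that divides the coefficients of all those monomials of $P^M$ in which every exponent is less than $\kappa M+\log_2M$.

\begin{theorem}\label{thm:main}
For every $k\ge2$ there are constants $c,C>0$ and a set of integers $j$ of density one along which
\[
\Delta(j,k)=\frac{2^k-1}{k}\Big(j+2\lambda_k\big(\lfloor j/2\rfloor\big)\Big)+o(\log j)
\]
and $c\log j\le\lambda_k(\lfloor j/2\rfloor)\le C\log j$.
\end{theorem}

Thus $\Delta(j,k)-\kappa j$ is determined up to a factor $1+o(1)$. For two and three hyperplanes the valuation can be evaluated.

\begin{theorem}\label{thm:23}
Along a set of integers $j$ of density one,
\[
\Delta(j,2)=\tfrac32j+\big(\tfrac32+o(1)\big)\log_2j,\qquad
\Delta(j,3)=\tfrac73j+\big(\tfrac{14}3+o(1)\big)\log_2j .
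\]
\end{theorem}

Some $j$ have to be excluded here, since $\Delta(2^t-1,2)=3\cdot2^{t-1}-1$. The error term in Theorem~\ref{thm:main} comes from the nilpotence theorem and is not effective, so we obtain no new exact values. For $k\ge4$ we do not know whether $\lambda_k(M)/\log M$ converges along a set of density one.

\subsection{Set-up and terminology}
A \emph{mass} is a finite Borel measure on $\R^d$ for which hyperplanes are null sets. An arrangement of $k$ hyperplanes \emph{equiparts} it if the $2^k$ orthants have equal measure. If any $j$ masses can be equiparted in $\R^d$, then by projection the same holds in all higher dimensions. Also, $\Delta(j,k)$ is nondecreasing in $j$.

``Almost all'' refers to natural density, and logarithms are binary. The positive constants $c,C$ depend only on $k$ and may change from line to line. We write $\nu$ for the $2$-adic valuation, $(x)$ for the ideal $(x_1,\dots,x_k)$, and $(x^h)$ for $(x_1^h,\dots,x_k^h)$.

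Let $w(J,h)$ be the least valuation of a coefficient in $P^J$ of a monomial with all exponents less than $h$, or $\infty$ if there is no such monomial. A real $J$ is read as $\max(0,\lceil J\rceil)$. The function $w$ is nondecreasing in $J$ and nonincreasing in $h$, and $\lambda_k(M)=w(M,\kappa M+\log M)$.

\subsection{Summary of known results}
Our starting point is the review by Blagojevi\'c, Frick, Haase \& Ziegler \cite{BFHZ}. The general upper bound recorded there,
\[
\Delta(j,k)\le j+(2^{k-1}-1)2^{\lfloor\log j\rfloor},
\]
is due to Mani-Levitska, Vre\'cica \& \v{Z}ivaljevi\'c \cite{MVZ}. It is obtained by reducing $P^j$ modulo~$2$. Kliem \cite{Kli} gave the bound $\frac12(2^{k-1}+1)j$ when $j\ge2$ is a power of two. For $k\ge3$ both bounds exceed $\kappa j$ by a constant factor.

The Ramos conjecture holds for $k=2$ when $j$ differs from a power of two by at most one, and for $(j,k)=(1,3),(2,3),(4,3)$; see \cite{Had,MVZ,BFHZ,BFHZ2}. The counterexamples are $\Delta(1,4)=5$ by Sober\'on \cite{Sob} and $\Delta(4n-2,2)\ge6n-2$ for $n\ge2$ by Frick \cite{Fri}. Both improve the Ramos bound by one.

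\subsection{Outline and sources of the methods}
Section~\ref{sec:top} relates the problem to a stable Euler class, and Section~\ref{sec:coeff} studies the function $w$. The factor $2\kappa$ in front of $\lambda_k$ comes from the relation $2=(v_k+\cdots)\,e$ in Drinfeld's ring of level structures \cite{Dri}, where $e$ is the Euler class for two masses. Because of it, each factor $2$ in the coefficients of $P^M$ costs as much as two further masses. Section~\ref{sec:upper} shows that it costs no more, and Section~\ref{sec:vanish} that it costs no less. In Section~\ref{sec:masses} we construct masses from the vanishing of the Euler class. Section~\ref{sec:end} completes the proofs.

Several ideas are borrowed. The model for Section~\ref{sec:upper} is the nonimmersion theorem of Davis \cite{Dav}, which concerns the group $(\Z/2)^2$. Proposition~\ref{prop:log} is a $2$-adic relative of the theorem of Duistermaat \& van der Kallen \cite{DK}. Its proof follows the approach of Esnault \& Viehweg \cite{EV} to injectivity theorems, with denominators controlled as by Abbott, Kedlaya \& Roe \cite{AKR}. Section~\ref{sec:vanish} uses the power maps from the Adams conjecture, compare Sullivan \cite{Sul}, and combines Adams operations with the nilpotence theorem in the spirit of Burklund \cite{Bur1}. Counterexamples were obtained by perturbing a rotationally invariant mass in \cite{Sob}. We remove the equipartitions by a Whitney-type argument, as Mabillard \& Wagner \cite{MW} did for Tverberg points.

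\section{Transition to equivariant topology}\label{sec:top}

\subsection{The groups and the test space}
Let $G=(\Z/2)^k$, let $\Sk$ be the symmetric group on $k$ letters, and put $W=G\rtimes\Sk$. We identify the nonempty sets $S\subseteq\{1,\dots,k\}$ with the nonzero vectors of $\F_2^k$. The real $W$-representation $U$ has one coordinate for each~$S$. The $i$-th generator of $G$ changes the sign of the coordinates with $i\in S$, and $\Sk$ permutes the coordinates.

For a mass $\mu$ and $k$ oriented hyperplanes with sign functions $s_1,\dots,s_k$, the vector $(\int\prod_{i\in S}s_i\,d\mu)_S\in U$ vanishes exactly at the equipartitions. This gives the usual criterion; see \cite[Sec.\,2]{BFHZ}.

\begin{proposition}\label{prop:cstm}
If there is no $G$-equivariant map $(S^d)^k\to S(U^{\oplus j})$, then $\Delta(j,k)\le d$.
\end{proposition}

\subsection{The stable Euler class}
For a spectrum $E$ and a virtual vector bundle $\xi$ over a space $B$, let $E^\xi(B)=[B^{-\xi},E]$. This is $\pi_0$ of the spectrum of sections of $E\wedge S^\xi$. We write $E^*(B)$ if the twist is clear, and $\Sp$ for the sphere spectrum. The zero section of a vector bundle $\xi$ defines its \emph{stable Euler class} in $\Sp^\xi(B)$.

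Suppose that $B$ is a closed manifold. Then this class is dual to the normal bordism class of the zero set of a transverse section. If $\dim B\le2\operatorname{rank}\xi-3$, it vanishes if and only if $\xi$ has a nowhere zero section \cite{Kos,CJ}.

The group $W$ acts freely on the Stiefel manifold $\St_d$ of orthonormal $k$-frames in $\R^d$. In Section~\ref{sec:masses} we prove the following counterpart of Proposition~\ref{prop:cstm}.

\begin{theorem}\label{thm:real}
Let $d$ be large in terms of $k$, and let $0\le\dim\St_d-qD\le\sqrt d$. If the stable Euler class of $U^{\oplus q}$ over $\St_d/W$ vanishes, then $\Delta(q+1,k)>d$.
\end{theorem}

\section{The central coefficients of $P^J$}\label{sec:coeff}

The following theorem contains all the arithmetic that the topology will need.

\begin{theorem}\label{thm:typical}
Almost all $M$ have the following properties, where $\lambda=\lambda_k(M)$ and $\eta=\lceil C(\log\log M)^2\rceil$.
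\begin{enumerate}
\item $c\log M\le\lambda\le C\log M$.
\item If $Q\le M^{1/4}$ is a power of two and $|J-M/Q|,\,|h-\kappa M/Q|\le M^{1/4}$, then $w(J,h)\ge c\log M$.
\item If $J,h$ are integers with $|J-M|,\,|h-\kappa M|\le\log^4M$, then $w(J,h)\ge\lambda-\eta$. If moreover $h\ge\kappa J+\eta$, then $w(J,h)\le\lambda+\eta$.
\end{enumerate}
\end{theorem}

We call such $M$ \emph{typical}. The proof consists of an upper bound for $w$, a lower bound, and a comparison of nearby coefficients.

A \emph{flat} is a subspace $0\ne L\subsetneq\F_2^k$. Let $b(L)$ be the number of standard basis vectors in $L$. We call $L$ a \emph{coordinate flat} if $b(L)=\dim L$. For a vector $\alpha=(\alpha_S)$ put $\alpha(L)=\sum_{0\ne S\in L}\alpha_S$. Define $\zeta_S=1-\kappa$ if $|S|=1$, and $\zeta_S=1$ otherwise. Then $\sum_S\zeta_S=0$ and
\[
\zeta(L)=2^{\dim L}-1-\kappa\, b(L).
\]
This is positive if $b(L)=0$. It is negative for coordinate flats, because $(2^r-1)/r$ increases with $r$. It is never zero: otherwise $D/(2^g-1)$ would divide $k$ for $g=\gcd(\dim L,k)\le k/2$, but this quotient exceeds $k$.

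\subsection{An upper bound for the valuations}

\begin{proposition}\label{prop:log}
For every large $N$ there is an integer $r=O(\log N)$ with $w(kN-r,DN)<r$.
\end{proposition}

\begin{proof}
Consider the torus over $\Z$ with homogeneous coordinates $y_S$, and write $x_i=y_{\{i\}}$. The indicator vectors of the members of each chain of flats span a cone, and these cones form a unimodular fan. Let $Y$ be its toric scheme. It has one boundary divisor $Y_L$ for each flat, along which $y^\alpha$ has order $\alpha(L)$.

Let $X\subset Y_{\F_2}$ be the closure of the locus $y_S=\ell_S(x)$. This is the wonderful model of De Concini \& Procesi \cite{DP}, that is, the iterated blow-up $\pi\colon X\to\mathbb P^{k-1}_{\F_2}$ of all rational linear subspaces. The variety $X$ and its closed boundary strata are products of such blow-ups. So they are connected, and their structure sheaves have no higher cohomology. Fix a toric divisor $H$ that is ample on $X$.

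The chart of $Y$ for a complete flag with adapted basis $S_1,\dots,S_k$ has coordinates $t_i=y_{S_i}/y_{S_{i+1}}$, and invertible coordinates $y_S/y_{S_i}$ for the other $S$ that first appear in the $i$-th member of the flag. On $X$ the latter are polynomials in $t$. Subtracting these polynomials, we see that the chart is open in an affine space with coordinates $(t,z)$. In these coordinates the boundary is $\prod t_i=0$, and the ideal $\cI$ of $X$ is $(2,z)$.

Put $n=\lceil C_1\log N\rceil$, $m=C_2n$ and $r=C_3n$, with large integer constants chosen in this order. Let $\Omega$ be the logarithmic de Rham complex of $Y$, and $\mathcal J$ its differential ideal generated by $\cI$. For a toric divisor $E$ consider the complex of sheaves on $X$
\[
\cC(E)=\Omega(E)/\mathcal J^n\Omega(E).
\]
We take $E=\operatorname{div}(y^{kN\zeta})-mH$ and $E^-=\min(E,0)$. The coefficient of $Y_L$ in $E$ is $O(N)$ and has the sign of $\zeta(L)$.

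The sets $X_i=\pi^{-1}\{x_i\ne0\}$ cover $X$. Their intersection meets $Y_L$ only if $b(L)=0$, so $E^-$ is zero there. The constant function $1$ on this intersection is thus a closed \v{C}ech cochain of top degree. It defines a hypercohomology class $\xi\in H^{k-1}(X,\cC(E^-))$.

\smallskip\noindent\emph{Step 1: $2^{n-1}\xi\ne0$.}
Let $B\subset X$ be the union of the divisors of the coordinate flats. Its dual complex is a $(k-2)$-sphere. Resolving $\cO_X(-B)$ by the structure sheaves of the strata gives $H^i(X,\cO_X(-B))=0$ for $i\ne k-1$.

The cochain $1$ also defines a class $\xi_1\in H^{k-1}(X,\cO_X(-B))$. The form $\bigwedge_{i<k}d\log(x_i/x_k)$ has order $\dim L-1-b(L)$ along $X\cap Y_L$, so it is a section of $\Omega_X^{k-1}(B)$. Its product with $\xi_1$ is the pullback of the generator of $H^{k-1}(\mathbb P^{k-1},\Omega^{k-1})$ under the birational map $\pi$. Hence $\xi_1\ne0$.

Send monomials to their Teichm\"uller representatives. This defines a ring map from $\cO_Y$ to the sheaf $\mathrm W_n\cO_X$ of Witt vectors of length $n$. It takes $\cI$ into the image of the Verschiebung $\mathrm V$, and so kills $\cI^n$. As $E^-$ is negative along $B$, we obtain maps
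\[
\cC(E^-)\to\cC^0(E^-)\to\ker(\mathrm W_n\cO_X\to \mathrm W_n\cO_B).
\]
They send $2^{n-1}\xi$ to $\mathrm V^{n-1}\xi_1$. The last sheaf is filtered by copies of $\cO_X(-B)$, which has no $H^{k-2}$. Therefore $\mathrm V^{n-1}\xi_1\ne0$.

\smallskip\noindent\emph{Step 2: $\xi$ is nonzero in $H^{k-1}(X,\cC(E))$.}
Pass from $E^-$ to $E$ one divisor $\{t=0\}$ at a time. Locally the quotient complex is a direct sum over the pole orders $i=1,\dots,A$, where $A=O(N)$. On the $i$-th summand, contraction with $t\partial_t$ is a null-homotopy of multiplication by $-i$. So the cohomology sheaves of the quotient are killed by $2^{\lfloor\log A\rfloor}$, and its hypercohomology by the $k$-th power of this number. The claim follows from Step~1 if $C_1$ is large.

\smallskip\noindent\emph{Step 3: $\xi$ is nonzero in $H^{k-1}(X,\cC^0(E))$.}
It suffices to show that no term of $\cC(E)$ has cohomology below degree $k-1$. The $\cI$-adic graded pieces of these terms have the form $\operatorname{Sym}^a(\cI/\cI^2)\otimes\mathcal G(-mH)$, where $a<n$ and $\mathcal G$ belongs to a fixed finite list of vector bundles on $X$. Choose a simplicial resolution of the dual of $\cI/\cI^2$ by finite sums of powers of $\cO(H)$, and apply the $a$-th divided power. This resolves the dual of $\operatorname{Sym}^a(\cI/\cI^2)$, and in degrees at most $k$ only the bundles $\cO(iH)$ with $|i|\le Ca$ occur. Serre duality and Serre vanishing now give the claim if $C_2$ is large.

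\smallskip\noindent\emph{Step 4.}
Put $J=kN-r$ and suppose that $P^J\in(2^n)+(x^{DN})$. Let $\Pi=\prod y_S$, and let $\mathfrak b$ be the ideal generated by $2$ and all $y_S-\ell_S(x)$. Since $\Pi\equiv P$ modulo $\mathfrak b$, there are homogeneous polynomials $g_i(y)$ with $\Pi^{J+n}\equiv\sum_ix_i^{DN}g_i$ modulo $\mathfrak b^n$. Put $s_i=x_i^{DN}g_i/\Pi^{J+n}$. Then
\[
y^{kN\zeta}s_i=\Pi^{r-n}g_i\Big/\prod_{i'\ne i}x_{i'}^{DN}.
\]
As $\Pi$ vanishes on every $Y_L$, for large $C_3$ the function $s_i$ is a section of $\cO(E)$ over $\bigcap_{i'\ne i}X_{i'}$. For the same reason $\sum s_i=1$ in $\cC^0(E)$ over $\bigcap_iX_i$. So $\xi$ is a coboundary in $\cC^0(E)$, contrary to Step~3. Hence $w(J,DN)<n\le r$.
\end{proof}

\subsection{A lower bound for the valuations}

\begin{proof}[Proof of Theorem~\ref{thm:typical}(2)]
For real $y,n\ge0$ put
\[
\widetilde w(y,n)=w\big(k(y-n),D(y+n)\big),\qquad u(y)=\inf_{n\ge0}\big(\widetilde w(y,n)+n/8\big).
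\]
Let $Q$ be a power of two, and write $P^Q=P(x^Q)+2g$, where $x^Q=(x_1^Q,\dots,x_k^Q)$. For $J=QJ'+r$ with $0\le r<Q$ we have
\begin{equation}\label{eq:frob}
P^J=\sum_{l\ge0}\binom{J'}{l}2^lg^lP^rP(x^Q)^{J'-l}.
\end{equation}
Consequently
\begin{equation}\label{eq:frob2}
\widetilde w(Qy,n)\ge\min_{l\ge0}\big(l+\widetilde w(y,n/Q+1+l)\big).
\end{equation}
The $l$-th term here, increased by $n/8$, is at least $u(y)+\frac18(7l+n-n/Q-1)$. Thus $u(Qy)\ge u(y)-\frac18$.

Since $\kappa<2^{k-1}$, we can fix integers $t,R$ with $k(R-16)\ge2^t$ and $D(R+17)\le Q_0:=2^{t+k-1}$. We claim that
\begin{equation}\label{eq:gain}
u(Q_0y)\ge u(y)+\tfrac34\qquad\text{if }\ R\le Q_0(y-\lfloor y\rfloor)<R+1 .
\end{equation}
The estimate above settles the terms with $l\ge1$ or $n\ge16$. Let $l=0$, $n<16$ and $N=\lfloor y\rfloor$. Then $J'=kN$ and $r\ge2^t$ in \eqref{eq:frob}, and we consider exponents less than $Q_0DN+Q_0$. The only monomial of $P(x^{Q_0})^{kN}$ that contributes is $(x_1\cdots x_k)^{Q_0DN}$. Modulo $2$ we have $P\equiv\sum_{\sigma\in\Sk}\prod_ix_{\sigma(i)}^{2^{i-1}}$, see \cite[Sec.\,3.2]{BFHZ}, and so $P^r\in(2)+(x^{Q_0})$. This supplies one more factor $2$ and proves \eqref{eq:gain}.

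The hypothesis of \eqref{eq:gain} prescribes a fixed block of binary digits. For almost all $M$ this block has at least $c\log M$ disjoint occurrences in the expansion of $M/k$ between the positions $0.6\log M$ and $0.9\log M$. Each occurrence gains $\frac34$, and the passage to the next one loses at most $\frac18$. Hence $u(M/(k2^i))\ge c\log M$ whenever $1\le2^i\le2\sqrt M$.

Now let $Q'$ be the least power of two with $Q'\ge M^{1/4}$. By \eqref{eq:frob2} we get $\widetilde w(M/(kQ),M^{1/4})\ge u(M/(kQQ'))-\frac14$, which proves (2).
\end{proof}

\subsection{Comparing nearby coefficients}
We work in the $2$-adic completion of $\Z(\!(x_1)\!)\cdots(\!(x_k)\!)$, where every polynomial that is nonzero modulo $2$ is invertible. Let $\CT$ denote the constant term. For an integer vector $\alpha$ with $\sum_S\alpha_S=0$ put $\ell^\alpha=\prod\ell_S^{\alpha_S}$ and $I(\alpha)=\CT\ell^\alpha$. Using the Euclidean norm, define
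\[
\Phi_\varepsilon(y)=\min_\alpha\big(\nu(I(\alpha))+\varepsilon\|\alpha-y\zeta\|\big),\qquad 0<\varepsilon\le\tfrac14 .
\]
The coefficients of $P^J$ are among the numbers $I(\alpha)$. So Proposition~\ref{prop:log} gives
\begin{equation}\label{eq:Phi}
\Phi_\varepsilon(y)\le C\log y\qquad(y\ge2).
\end{equation}

\begin{lemma}\label{lem:move}
Suppose that $\alpha$ attains $\Phi_\varepsilon(y)$ and that $\rho=\|\alpha-y\zeta\|\ge C$. Then there are a flat $L$ and an integer $A$ with $|A-y\zeta(L)|\le C\rho$ and $\nu(A)\ge c\varepsilon\rho$.
\end{lemma}

\begin{proof}
The entries of $\delta=\alpha-y\zeta$ sum to zero. So the sets $S$ split into two nonempty classes, \emph{low} and \emph{high}, whose entries are separated by at least $g=\rho/D^2$. Put $n=\lfloor g/4\rfloor$. A \emph{step} moves one unit from one entry of $\alpha$ to another. It is \emph{good} if it moves from a high entry to a low one.

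After $p\le2n$ good steps, $\|\delta\|^2$ has dropped by at least $2gp-2p^2\ge gp$, so $\|\delta\|$ has dropped by at least $p/(2D^2)$. An arbitrary step raises $\|\delta\|$ by at most $2$. Suppose that $\alpha'$ arises by $p$ good and $l$ arbitrary steps, where $n\le p+l\le2n$. Then the minimality of $\alpha$ gives
\begin{equation}\label{eq:steps}
\nu\big(2^lI(\alpha')\big)\ge\nu(I(\alpha))+l-2\varepsilon l+\frac{\varepsilon p}{2D^2}\ge\nu(I(\alpha))+\frac{\varepsilon n}{2D^2}.
\end{equation}

Assume that a high $S$ lies in the $\F_2$-span of the low sets. Then $\ell_S$ is a sum of low forms and twice a linear form. Substitute this into the numerator of $\ell^\alpha(\ell_S/\ell_S)^n$. This expresses $I(\alpha)$ as an integer combination of terms as in \eqref{eq:steps}, which is impossible. Hence the low sets are the nonzero vectors of a flat $L$.

Let $\pi$ be a projection of the linear forms over $\Z_2$ onto the span of the $\ell_S$, where $S$ runs through a basis of $L$. For low $S$ we have $\pi\ell_S=\ell_S+2r_S$ with a linear form $r_S$. Write $\ell^\beta=\ell^\alpha/(x_1\cdots x_k)$, so that $I(\alpha)$ is the residue of $\ell^\beta dx$. The formal substitution $\ell\mapsto\ell+\tau\pi\ell$ preserves residues, because the $\tau$-derivative of the substituted form is exact. Its Jacobian is $(1+\tau)^{\dim L}$. With $A_0=\beta(L)+\dim L$ we get
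\[
(1+\tau)^{n-A_0}I(\alpha)=\CT\Big[\ell^\alpha(1+\tau)^n
\prod_{S\text{ low}}\Big(1+\frac{2\tau\, r_S}{(1+\tau)\ell_S}\Big)^{\beta_S}
\prod_{S\text{ high}}\Big(1+\frac{\tau\,\pi\ell_S}{\ell_S}\Big)^{\beta_S}\Big].
\]
The first product contributes arbitrary steps, and the second contributes good ones. A term with $l$ and $p$ of these carries the factor $2^l\tau^{l+p}(1+\tau)^{n-l}$. This contains $\tau^{2n}$ only if $n\le p+l\le2n$. By \eqref{eq:steps},
\[
\nu\binom{n-A_0}{2n}\ge\frac{\varepsilon n}{2D^2}.
\]
The valuation of a binomial coefficient is at most the largest valuation of a factor of its numerator. This yields $A$ with $|A-A_0|\le n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:typical}(1) and (3)]
Each $k\zeta(L)$ is a nonzero integer. So for almost all $M$, every integer within $\log^6M$ of some $M\zeta(L)$ has valuation at most $7\log\log M$. Fix such an $M$, and put $\varepsilon_1=\log^{-4}M$ and $\Phi=\Phi_{\varepsilon_1}(M)$.

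Let $|y-M|\le2\log^4M$ and $\varepsilon_1\le\varepsilon\le\frac14$. By \eqref{eq:Phi}, a minimizer for $\Phi_\varepsilon(y)$ has $\rho\le C\log^5M$. Lemma~\ref{lem:move} then gives $\varepsilon\rho\le C\log\log M$. Thus doubling $\varepsilon$ raises $\Phi_\varepsilon(y)$ by at most $C\log\log M$. Since $\Phi_{\varepsilon_1}(y)=\Phi+O(1)$, we obtain
\begin{equation}\label{eq:harnack}
\Phi_{1/4}(y)=\Phi+O\big((\log\log M)^2\big).
\end{equation}

Let $J,h$ be as in (3). Each coefficient counted by $w(J,h)$ is some $I(\alpha)$ with $\|\alpha-M\zeta\|\le C\log^4M$. Hence $w(J,h)\ge\Phi-C$.

Conversely, take a minimizer $\alpha$ for $\Phi_{1/4}(y)$, where $y=J+C'\log\log M$ and $C'$ is large. It has $\rho=O(\log\log M)$ and $\alpha_S\ge J$ for $|S|\ge2$. If $h\ge\kappa J+\eta$, then $\ell^\alpha$ is a polynomial multiple of $P^J/(x_1\cdots x_k)^{h-1}$. Hence $w(J,h)\le\nu(I(\alpha))\le\Phi+O((\log\log M)^2)$.

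Both estimates apply to $\lambda$ itself, so
\begin{equation}\label{eq:lambda}
\lambda_k(M)=\Phi_{1/4}(M)+O\big((\log\log M)^2\big),
\end{equation}
and (3) follows. Part (1) follows from \eqref{eq:Phi}, \eqref{eq:lambda} and part (2).
\end{proof}

\section{The upper bound for $\Delta(j,k)$}\label{sec:upper}

\begin{theorem}\label{thm:upper}
For typical $M$ we have $\Delta(2M+2,k)\le2\kappa\big(M+\lambda_k(M)\big)+O(\eta)$.
\end{theorem}

We show that an Euler class in complex cobordism is nonzero. In this section and the next, spectra are localized at $2$.

\subsection{The ring of level structures}
Let $v_i\in MU^*$ be the coefficient of $t^{2^i}$ in the $2$-series $[2](t)$. Then $v_0=2$, the other $v_i$ belong to a system of polynomial generators, and $[2](t)\equiv v_it^{2^i}+\cdots$ modulo $(v_0,\dots,v_{i-1})$. Let $\Lambda\subset MU^*$ be the polynomial ring over $\Z_{(2)}$ on all generators except $v_1,\dots,v_{k-1}$.

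By Landweber \cite{Lan}, $MU^*(BG)$ is the quotient of $MU^*[[x_1,\dots,x_k]]$ by the regular sequence $[2](x_1),\dots,[2](x_k)$. Let $x_S$ be the formal sum of the $x_i$ with $i\in S$, and $x_\emptyset=0$. The Euler class of $U\otimes\mathbb C$ is $e=\prod_{S\ne\emptyset}x_S$. Below, $\gr$ refers to the $(x)$-adic filtration.

\begin{lemma}\label{lem:R}
There is a quotient ring $R$ of $MU^*(BG)$ with the following properties.
\begin{enumerate}
\item $\gr R=(\Lambda/2)[x_1,\dots,x_k]$.
\item In $R$ we have $2=ze$, where $z\equiv v_k$ modulo $(x)$.
\item The kernel of $MU^*(BG)\to R$ is killed by $e^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $R_0=MU^*$ and $R_i=R_{i-1}[[x_i]]/(\varphi_i(x_i))$, where
\[
\varphi_i(t)=[2](t)\Big/\prod_{S\subseteq\{1,\dots,i-1\}}(t-x_S).
\]
We show by induction that $\gr R_i=MU^*/(v_0,\dots,v_{i-1})[x_1,\dots,x_i]$. Given this, $R_i$ is a domain in which the $x_S$ with $S\subseteq\{1,\dots,i\}$ are distinct roots of $[2](t)$. So $\varphi_{i+1}$ is defined. Its initial form is the nonzero divisor $v_i$, which completes the induction.

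Put $R=R_k$. Part (2) is the linear term of the equation that defines $\varphi_{k+1}$. In $MU^*(BG)$ the difference $x_i-x_S$ is a unit multiple of $x_{S\cup\{i\}}$ for $i\notin S$. Hence lifts of the $\varphi_i(x_i)$ satisfy $e\varphi_i\in(\varphi_1,\dots,\varphi_{i-1})$, which gives (3).
\end{proof}

\begin{lemma}\label{lem:koszul}
Let $Z$ be $(\CP^{h-1})^k$ or the $2N$-skeleton of $(\CP^\infty)^k$, and let $\mathfrak a$ be $(x^h)$ or $(x)^{N+1}$, respectively. Let $B$ be the preimage of $Z$ in $BG=(\RP^\infty)^k$. Then $e^{k^2}$ kills the kernel and the cokernel of $MU^*(BG)/\mathfrak a\to MU^*(B)$.
\end{lemma}

\begin{proof}
The space $B$ is a fiber product of $k$ circle bundles over $Z$ with Euler classes $[2](x_i)$. Their Gysin sequences give a spectral sequence that converges to $MU^*(B)$ and starts from the Koszul homology groups
\[
\operatorname{Tor}_p^{MU^*[[x]]}\big(MU^*(BG),\,MU^*[[x]]/\mathfrak a\big),\qquad0\le p\le k .
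\]
Our map is its edge map. Multiplication by $e^k$ on $MU^*(BG)$ factors through $R$. The higher Tor groups vanish for $R$, since $x_1,\dots,x_k$ is $R$-regular and $MU^*[[x]]/\mathfrak a$ is a finite extension of copies of $MU^*$. So $e^k$ kills each of the $k$ columns with $p>0$.
\end{proof}

\subsection{An extremal coefficient}

\begin{lemma}\label{lem:extremal}
Fix $h\ge1$. Let $J\ge0$ be the least integer that maximizes $J-(D+1)w(J,h)$, and put $w=w(J,h)$. Then $e^{J-w}\ne0$ in $R/(x^h)$.
\end{lemma}

\begin{proof}
Lift $ze$ to a series $E=v_kP+\delta\in\Lambda[[x]]$ with $\delta\in(x)^{D+1}$. Comparing associated graded rings shows that $R/(x^h)=\Lambda[x]/((x^h)+(2-E))$. If $e^{J-w}$ vanishes in this ring, then so does $2^{J-w}$. Then
\[
\frac{2^{J-w}}{2-E}=\sum_{i\ge0}2^{J-w-i-1}E^i
\]
has coefficients in $\Lambda$ modulo $(x^h)$.

Take a monomial $x^a$ that attains $w(J,h)$. The term $(v_kP)^J$ contributes to its coefficient with valuation $-1$. Every other contribution comes from some $(v_kP)^{J'}\delta^l$ with $l\ge1$ and $(D+1)l\le D(J-J')$. By the choice of $J$ we have $w(J',h)>w-(J-J')/(D+1)$. So this contribution has valuation at least $J-w-J'-l-1+w(J',h)>-1$. This is a contradiction.
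\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Put $J_1=M+1+k^2+\lambda+(2D+1)\eta$ and $h=\lceil\kappa J_1\rceil+\eta$. By Theorem~\ref{thm:typical}(3), the numbers $J,w$ of Lemma~\ref{lem:extremal} satisfy
\[
J-(D+1)w\ge J_1-(D+1)(\lambda+\eta).
\]
Together with $J\le h/\kappa$ this gives $J=M+O(\log M)$, and therefore $w\ge\lambda-\eta$. Adding $Dw\ge D(\lambda-\eta)$ to the displayed inequality, we get $J-w\ge M+1+k^2$.

By Lemmas~\ref{lem:extremal} and~\ref{lem:koszul}, the Euler class $e^{M+1}$ of $U^{\oplus(2M+2)}$ is nonzero on $(\RP^{2h-1})^k$. Proposition~\ref{prop:cstm} gives $\Delta(2M+2,k)\le2h-1$.
\end{proof}

\section{The vanishing of the stable Euler class}\label{sec:vanish}

\begin{theorem}\label{thm:vanish}
Let $0<\varepsilon<1$, let $M$ be typical and large, and let $d$ be the largest even integer with $d\le2\kappa\big(M+(1-\varepsilon)\lambda_k(M)\big)$. Then the stable Euler class of $U^{\oplus(2M-2)}$ over $\St_d/W$ vanishes integrally.
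\end{theorem}

We split the Euler class into two factors. The larger one is divisible by almost the same power of $2$ as the coefficients of $P^M$ (Proposition~\ref{prop:div}). The smaller one is killed by that power (Proposition~\ref{prop:torsion}).

\subsection{Nilpotence and the Adams operation}
Write $\Sp_s=\tau_{\le s}\Sp$. The map $\Sp^\xi(B)\to\Sp_s^\xi(B)$ is injective if $\dim B-\operatorname{rank}\xi\le s$. Let $\overline{MU}$ be the fiber of $\Sp\to MU$. We use the nilpotence theorem \cite{DHS} in the following form, due to Hopkins and Smith; see \cite{Mat} and \cite[App.\,B]{BHS}.

\emph{There are integers $f(s)\ge1$ with $f(s)=o(s)$ such that $\overline{MU}^{\wedge f(s)}\to\Sp\to\Sp_s$ is null.}

So a class of Adams--Novikov filtration at least $f(s)$ vanishes in $\Sp_s$-cohomology. Moreover, for $f=f(s)$ the map $\Sp\to\Sp_s$ factors through $\Tot_f MU^{\wedge(\bullet+1)}$, which is the cofiber of $\overline{MU}^{\wedge(f+1)}\to\Sp$. By connectivity it also factors through $\Tot_fK^\bullet$, where
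\[
K^\bullet=\tau_{\le T}\,MU^{\wedge(\bullet+1)},\qquad T=s+2f .
\]

The Adams operation $\psi\colon MU\to MU$ is the ring map that acts on $\pi_{2t}$ by $3^t$ and sends the orientation $x$ to $[3](x)/3$. The map $\psi^{\wedge(m+1)}$ acts on $\pi_{2t}MU^{\wedge(m+1)}$ by $3^t$. The maps $\psi\wedge\dots\wedge\psi\wedge1\wedge\dots\wedge1$ form a cosimplicial homotopy, in the homotopy category, from $\psi^{\wedge(\bullet+1)}$ to the identity.

\subsection{Divisibility of the Euler class}
Let $Z=(\CP^{h-1})^k$ with $h\le\infty$. Let $L_i$ be the hyperplane bundle of the $i$-th factor, $L_S=\bigotimes_{i\in S}L_i$, and $V=\bigoplus_SL_S$. The group $\Sk$ acts on $Z$ and on $V$. Let $\theta$ be the stable Euler class of $V$ over the Borel construction $Z_{h\Sk}$. Under the natural map $\St_{2h}/W\to Z_{h\Sk}$ the bundle $V$ pulls back to $U\otimes\mathbb C=U^{\oplus2}$. We write $\tr$ and $\res$ for transfer and restriction along $Z\to Z_{h\Sk}$.

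Fix $s$, let $f$ and $T$ be as above, and put $b=6f$. For $n\ge5$ put
\[
Q_n=4^b\,2^{n+\lceil\log(T+1)\rceil},\qquad K_n=C_0\,n(f+1)(T+1),
\]
where $C_0$ is the constant from the proof of Lemma~\ref{lem:top}.

\begin{proposition}\label{prop:div}\leavevmode
\begin{enumerate}
\item For each $n\ge5$, some power of $\theta$ is a transfer in $(\Sp_s/2^n)^*(Z_{h\Sk})$.
\item Let $h<\infty$ and $n\ge5$. Let $J$ be even, and let $J_1\le J$ be a positive multiple of $4^bQ_b$. Suppose that
\[
w(J_1/Q_b-2^b,\,h/Q_b)\ge b\qquad\text{and}\qquad w(J-T,h)\ge n+b .
\]
Then $\theta^{J+K_n}$ is divisible by $2^n$ in $\Sp_s^*(Z_{h\Sk})$.
\end{enumerate}
\end{proposition}

The proof uses an additional symmetry. Let $\Fr\colon Z\to Z$ cube all homogeneous coordinates. It is covered by the cubing maps $L_S\to L_S^{\otimes3}=\Fr^*L_S$. These are $2$-local equivalences on the compactified fibers, preserve the zero sections, and commute with $\Sk$. Thus the monoid $\Sk\times\N$ acts on the bundle of $2$-local spheres $S^V$, and $\theta$ refines to an equivariant class. Likewise the stable Euler class $\theta_i$ of $L_i$ is $\N$-equivariant. For finite $h$ we have $\theta_i^h=0$ equivariantly, because the coordinates form an equivariant nowhere zero section of $L_i^{\oplus h}$.

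For an integer combination $\xi$ of the $L_S$, let $C^\bullet_\xi$ be the cosimplicial spectrum of sections of $K^\bullet\wedge S^\xi$ over $Z$. Then
\[
\pi_*C^m_\xi=\pi_*K^m[[x]]/(x^h)\cdot u_\xi ,
\]
where $u_\xi$ is the Thom class. These groups are even and torsion-free. The ideal $\mathfrak n$ generated by the coefficients of positive degree satisfies $\mathfrak n^{T+1}=0$. The class $\theta$ maps to $e\,u_V$, where $e=\prod x_S\equiv P$ modulo $\mathfrak n$. Define
\[
A_p=\bigoplus_{J\text{ even}}\pi_0\big(\Tot\tau_{[0,2p]}C^\bullet_{JV}\big/2^n\big)^{h(\Sk\times\N)},\qquad
A'_p=\bigoplus_{\xi}\pi_0\big(\Tot\tau_{[0,2p]}C^\bullet_{\xi}\big/2^n\big)^{h\N},
\]
where $\xi$ has even coefficients. We allow $n=\infty$, meaning no reduction.

The Moore spectrum $\Sp/2^n$ is an $E_2$-ring for $n\ge5$ \cite{Bur2}, and the square of an invertible object has trivial self-braiding. So $A_p$ and $A_p'$ are commutative graded rings; compare \cite{Dug}. They receive the equivariant stable Euler classes. Since the Postnikov filtration is multiplicative, the connecting map that obstructs lifting from $A_{p-1}$ to $A_p$ is a derivation \cite[Ch.\,4]{HR}.

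\begin{lemma}\label{lem:weights}
The kernel of $A_f\to A_0$ is killed by $2^b$. The $2^b$-th power of every homogeneous element of $A_0$ lifts to $A_f$. Two elements of $A_f$ of the same degree with the same image in $A_0$ have the same $2^b$-th power. The same holds for $A'$. Finally, $A_0'$ is the equalizer of the two cofaces on $\bigoplus_\xi\pi_0C^0_\xi/2^n$, and $A_0\subseteq A_0'$.
\end{lemma}

\begin{proof}
On $\pi_{2p}C^m_\xi$ we have $\psi^{\wedge(m+1)}=3^p\,\Fr$. Indeed, this relation holds on the coefficients, and it holds on the $x_i$ because $\Fr^*x_i=[3](x_i)$. It holds on $u_{L_S}$, because both maps fix $x_Su_{L_S}$ and $x_S$ is a nonzero divisor for $h=\infty$.

The cosimplicial homotopy from $\psi^{\wedge(\bullet+1)}$ to the identity commutes with $\Sk$. Therefore $\Fr$ acts by $3^{-p}$ on the cohomology of the complex $\pi_{2p}C_\xi^\bullet/2^n$, and for $\xi=JV$ also on its $\Sk$-hypercohomology. For $p=0$ this gives the last assertion. For $p\ge1$ it shows that the homotopy groups of the $p$-th layer are killed by $n_p=4^{\nu(3^p-1)}$, since $\N$-fixed points are the fiber of $\Fr-1$.

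So the kernel of $A_p\to A_{p-1}$ is a square-zero ideal killed by $n_p$, and by the Leibniz rule all $n_p$-th powers lift. Since $\nu(3^p-1)\le\nu(p)+2$, the product $n_1\cdots n_f$ divides $2^b$.
\end{proof}

\begin{lemma}\label{lem:top}
Let $n<\infty$ and $E_J=\Tot_f\tau_{>2f}C^\bullet_{JV}\big/2^n$. Then $\pi_iE_J=0$ for $i\le0$, and multiplication by $\theta^{K_n}$ is zero on $\pi_0(E_J^{h\Sk})$.
\end{lemma}

\begin{proof}
Modulo $2$, the polynomial $P$ is a symmetric multiple of the Vandermonde determinant. Hence
\begin{equation}\label{eq:trace}
P\equiv\sum_{\sigma\in\Sk}\sigma g_0\pmod2
\end{equation}
for a homogeneous integer polynomial $g_0$. Let $\T=(S^1)^k$, and consider $\delta=e-\tr g_0\in MU^*(B(\T\rtimes\Sk))$.

We claim that $\delta$ restricts to zero in the mod $2$ cohomology of every elementary abelian $2$-subgroup $H$. For $H\subseteq\T$ this is \eqref{eq:trace}. Otherwise $\tr g_0$ restricts to a sum of transfers from a proper subgroup of $H$, and these vanish. Also, some element of $H$ swaps two indices $i,i'$. The elements of $H$ that do so are involutions, so they act trivially on $L_i\otimes L_{i'}$, and they generate the stabilizer of $\{i,i'\}$. Thus $V^H\ne0$, and $e$ restricts to zero too.

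By Quillen \cite{Qui}, a mod $2$ class that vanishes on all elementary abelian subgroups is nilpotent. So $\delta^{C_0}$ vanishes in mod $2$ cohomology, for some $C_0$ depending only on $k$. The $MU$-module $K^0/2^n$ has a filtration of length at most $n(T+1)$ by sums of shifts of $H\F_2$. Hence for $r=C_0n(T+1)$ the class $\delta^r$ is divisible by $2^n$ in $K^0$-cohomology. Therefore $\theta^r=\tr\beta+2^n\gamma$ in $K^m$-cohomology, for every $m$.

The Tot filtration of $E_J$ has $f+1$ layers, none of which has homotopy in degrees $\le0$. As $J$ varies, the $m$-th layers form an equivariant module over the $\tau_{\ge0}C^m_{JV}$. A class $y$ in $\pi_0$ of the homotopy fixed points of a layer thus satisfies $\theta^ry=\tr(\beta\res y)=0$. Now use $K_n=(f+1)r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:div}]
First let $5\le n<\infty$ be arbitrary, and put $Q=Q_n$. For homogeneous $y\in A'_0$ let $[y]\in A'_f$ be the $2^b$-th power of a lift of $y^{2^b}$. By Lemma~\ref{lem:weights} this lift of $y^{4^b}$ is well defined and multiplicative.

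For a monomial $x^a$ of degree $Dm$, let $\omega_a$ be the Thom class of the virtual bundle $mV-\sum a_iL_i$ of rank zero. Its two cofaces agree modulo $\mathfrak n$. As $2^n$ divides $\binom{Q/4^b}{i}$ for $1\le i\le T$, we have $\omega_a^{Q/4^b}\in A_0'$. The formula
\[
\iota(x^a)=\big[\omega_a^{Q/4^b}\big]\prod_i\theta_i^{Qa_i}
\]
defines an $\Sk$-equivariant ring map to $A'_f$ from the span of the monomials of degree divisible by $D$. It kills $x^a$ if some $a_i\ge h/Q$. For $g$ of degree $Dm$, the image of $\iota(g)$ in $A_0'$ is $g(x^Q)u_V^{Qm}$.

By \eqref{eq:trace} there is a polynomial $g$ with $P^{2^n}\equiv\sum_\sigma\sigma g$ modulo $2^n$. So $\res\tr\iota(g)=\iota(P^{2^n})$. Since $e^Q\equiv P(x^Q)$ modulo $2$, the classes $\theta^{2^nQ}$ and $\tr\iota(g)$ agree in $A_0$. Lemma~\ref{lem:weights} gives, for all $r\ge1$,
\begin{equation}\label{eq:poly}
\theta^{2^{n+b}Qr}=\big(\tr\iota(g)\big)^{2^br}=\tr\iota\big(g\,P^{2^{n+b}r-2^n}\big)\qquad\text{in }A_f .
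\end{equation}

(1) Write \eqref{eq:poly} as $\theta^J=\tr y$. Forget the action of $\N$ and pass from $\Tot$ to $\Tot_f$. As $\pi_{-1}E_J=0$, the class $y$ lifts to a class $\tilde y$ of $\Tot_f\tau_{\ge0}C^\bullet_{JV}/2^n$. Then $\theta^J-\tr\tilde y$ comes from $\pi_0(E_J^{h\Sk})$. By Lemma~\ref{lem:top}, $\theta^{J+K_n}$ is a transfer. Now apply the map $\Tot_fK^\bullet\to\Sp_s$.

(2) Use \eqref{eq:poly} with $b$ in place of $n$. By the first hypothesis, $\theta^{J_1}$ vanishes in the version of $A_f$ modulo $2^b$. Hence $\theta^J=2^b\gamma$ in the integral version of $A_f$. The image of $\gamma$ in the torsion-free group $\pi_0C^0_{JV}$ is $2^{-b}e^Ju_V^J$. This is divisible by $2^n$ by the second hypothesis, because $e^J$ is a multiple of $P^{J-T}$.

Now reduce modulo $2^n$. Then $\gamma$ lies in the kernel of $A_f\to A_0$, so $\theta^J=2^b\gamma$ is zero in $A_f$. As in (1), Lemma~\ref{lem:top} shows that $\theta^{J+K_n}$ vanishes in $(\Sp_s/2^n)^*(Z_{h\Sk})$.
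\end{proof}

\subsection{The order of the Euler class}
We also write $\theta$ for the stable Euler class of $V=U\otimes\mathbb C$ over $BW$ and $BG$.

\begin{proposition}\label{prop:torsion}
For every $\varepsilon>0$ there is an integer $C_\varepsilon$ such that, for all large $s$ and all $n\ge(1+\varepsilon)s/(2D)$, we have $2^n\theta^{C_\varepsilon s}=0$ in $\Sp_s^*(BW)$.
\end{proposition}

\begin{proof}
Fix a large $n_0$, and put $N=D(k+n_0)-1$ and $f_0=f(2Dn_0+k)$. Let $B\subset BG$ be the preimage of the $2N$-skeleton of $(\CP^\infty)^k$. It has dimension $2N+k$. By Lemma~\ref{lem:R}, $2^{n_0}e^k$ is a multiple of $e^{k+n_0}\in(x)^{N+1}$. So $2^{n_0}\theta^k\in\Sp^{kV}(B)$ has positive Adams--Novikov filtration.

Let $Y_J$ be the dual of the Thom spectrum $B^{-JV}$, so that $MU_*Y_J=MU^*(B)u_V^J$. Call a class of degree $2t$ \emph{pure} if $\psi$ multiplies it by $3^t$. All of $MU^*(BG)$ is even and pure, because $[3](x_i)=x_i$ there. The class $e\,u_V$ is pure too. Writing $\psi u_V=3^D\rho\,u_V$, we deduce that $\rho e=e$. So $e\,u_V^J$ is pure for every $J$. By Lemma~\ref{lem:koszul}, the map
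\[
\theta^{k^2+1}\colon Y_J\longrightarrow Y_{J+k^2+1}
\]
has even and pure image in $MU$-homology.

Hence the induced map of cobar complexes is zero in odd internal degree. On its image in internal degree $2t$, the map $\psi^{\wedge(\bullet+1)}$ acts by $3^t$, while it induces the identity on $E_2$. Now let $\gamma\in\pi_0Y_J$ have filtration at least $r\ge1$, so that it is represented in $E_2^{r,r}$. If $r$ is odd, then $\theta^{k^2+1}\gamma$ has filtration at least $r+1$. If $r$ is even, then $(3^{r/2}-1)\theta^{k^2+1}\gamma$ does. After $f_0$ such steps we reach zero:
\[
2^{n_1}\theta^{J_0}=0\ \text{ in }\Sp^*(B),\qquad n_1=n_0+3f_0,\quad J_0=k+(k^2+1)f_0 .
\]
The pair $(BG,B)$ is $(2N+1)$-connected. So the same equation holds in $\Sp_{s_0}^*(BG)$, where $s_0=2N-2DJ_0=2Dn_0-O(f_0)$.

We pass to $W$. In $\Sp_{s_0}^*(BW)$ the class $\theta$ has finite order, say $2^m\theta=0$ with $m\ge5$. By Proposition~\ref{prop:div}(1) for $h=\infty$, some power $\theta^{J}$ is a transfer from $BG$ modulo $2^m$. By Frobenius reciprocity, $2^{n_1}\theta^{J_0+J}$ is divisible by $2^m$. Hence $2^{n_1}\theta^{J_0+J+1}$ vanishes in $\Sp^*_{s_0}(BW)$.

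This class therefore lifts to $\tau_{>s_0}\Sp$, and its $\lceil s/s_0\rceil$-th power vanishes in $\Sp^*_s(BW)$. Since $f_0=o(n_0)$, we can choose $n_0$ with $n_1/s_0<(1+\varepsilon)/(2D)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vanish}]
The Euler class in question is $\theta^{M-1}$. Put $h=d/2$ and $s=kd-2D(M-1)=2D(1-\varepsilon)\lambda+O(1)$. By Theorem~\ref{thm:typical}(1), $s$ has order $\log M$. So $b=o(\log M)$ and $4^bQ_b=M^{o(1)}$.

Let $n=\lambda-\eta-b$. For large $M$ we have $n\ge(1+\varepsilon)s/(2D)$. Let $J$ be the largest even integer with $J+K_n+C_\varepsilon s\le M-1$. Then $J=M-O(\log^3M)$. Let $J_1$ be the largest multiple of $4^bQ_b$ that does not exceed $J$.

Parts (2) and (3) of Theorem~\ref{thm:typical} give the two hypotheses of Proposition~\ref{prop:div}(2). So $\theta^{J+K_n}$ is divisible by $2^n$ in $\Sp^*_s(\St_d/W)$. By Proposition~\ref{prop:torsion}, $\theta^{M-1}$ vanishes there. Since $\dim\St_d-2D(M-1)\le s$, it vanishes in $2$-local stable cohomotopy.

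Finally, $U$ has a nonzero $\Sk$-fixed vector. So the Euler class vanishes on the covering $\St_d/\Sk$, which has degree $2^k$. By the transfer it also vanishes after inverting $2$.
\end{proof}

\section{Masses without an equipartition}\label{sec:masses}

Here we prove Theorem~\ref{thm:real}. Test maps of masses are very special among equivariant maps. However, they can be prescribed freely on submanifolds of small dimension, and this suffices to cancel their zeros.

\subsection{Perturbations of a round mass}
We view a frame $y\in\St_d$ as the isometry $t\mapsto\sum t_iy_i$ from $\R^k$ to $\R^d$. Fix a smooth function $\chi\ge0$, not identically zero, with support in $(1,2)$. For $g\in C^\infty(S^{d-1})$ put $\tilde g(z)=\chi(|z|)g(z/|z|)$ and
\[
F^g_S(y)=\mathrm{p.v.}\int_{\R^S}\tilde g(y(t))\prod_{i\in S}\frac{dt_i}{t_i}.
\]
This defines a smooth $W$-equivariant map $F^g\colon\St_d\to U$.

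\begin{lemma}\label{lem:fourier}
If $F^{g_1},\dots,F^{g_q}$ have no common zero, then $\Delta(q+1,k)>d$.
\end{lemma}

\begin{proof}
Let $\rho_m$ be the real Schwartz function with Fourier transform $\tilde g_m^{\rm even}+\sqrt{-1}\,\tilde g_m^{\rm odd}$. The Fourier transform of the sign function is a multiple of $\mathrm{p.v.}\,1/t$. Hence $\int\rho_m(x)\prod_{i\in S}\operatorname{sgn}\langle x,y_i\rangle\,dx$ is a nonzero constant times $F_S^{g_m}(y)$.

Let $\rho_0=(1+|x|^2)^{-d}$. Its equipartitions are exactly the arrangements of pairwise orthogonal hyperplanes through the origin. For small $\delta>0$ the densities $\rho_0,\rho_0+\delta\rho_1,\dots,\rho_0+\delta\rho_q$ are positive, and they have no common equipartition.
\end{proof}

For $K\subseteq\St_d$ put $\langle K\rangle=\{y(t):y\in K,\ |t|=1\}$. Call a compact invariant submanifold $K$, possibly with boundary, \emph{thin} if the map $(K\times S^{k-1})/W\to S^{d-1}$ given by $(y,t)\mapsto y(t)$ is an embedding.

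\begin{lemma}\label{lem:interp}
If $K$ is thin, then every smooth equivariant map $H\colon K\to U$ is the restriction of some $F^g$. One can choose $g$ with support in any given neighborhood of $\langle\operatorname{supp}H\rangle$.
\end{lemma}

\begin{proof}
On $\langle K\rangle$ put $g(y(t))=\sum_Sc_{|S|}H_S(y)\prod_{i\in S}t_i$, with suitable constants $c_{|S|}>0$, and extend smoothly. By parity, the term for $S$ contributes only to $F_S^g$.
\end{proof}

\subsection{General position}
Put $s=\dim\St_d-qD$ and $p=k^2(s+3)$. We use three facts repeatedly.

First, $g\mapsto F_S^g(y)$ is supported on the unit sphere of $y(\R^S)$, and it has a nonzero density at generic points of that sphere. So such functionals are linearly independent if they belong to distinct subspaces: test a relation on a bump function at a generic point of a maximal subspace that occurs. They stay independent on the functions that vanish on a closed set, if that set contains none of the spheres.

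Second, suppose that affine conditions on $g$ depend smoothly on a point of an $m$-dimensional manifold. By Sard's theorem, a generic $g$ does not satisfy them at any point where more than $m$ of them are independent.

Third, $(2^\sigma-1)/\sigma<\kappa$ for $1\le\sigma<k$. So for large $d$ and $q-p-1\le q'\le q$ we have $q'D=kd-O(\sqrt d)$ and
\begin{equation}\label{eq:slack}
q'(2^\sigma-1)<\sigma d-cd,\qquad q'(2^k-2^\sigma)>(k-\sigma)d+cd\qquad(1\le\sigma<k).
\end{equation}

\begin{lemma}\label{lem:generic}
Let $q-p\le q'\le q$. For generic $g_1,\dots,g_{q'}$ the map $(F^{g_1},\dots,F^{g_{q'}})$ is transverse to $0$, and its zero set is thin.
\end{lemma}

\begin{proof}
Transversality holds because $g\mapsto F^g(y)$ is surjective for every $y$.

For injectivity, consider pairs of frames in different orbits whose spans meet in dimension $\sigma\ge1$. They depend on at most $(2k-\sigma)d+O(1)$ parameters. The subspaces spanned by subsets of both frames are the sums of mutually orthogonal minimal ones, of which there are at most $r=\min(\sigma,k-1)$. Vanishing at both frames thus imposes at least $q'(2D-2^r+1)$ independent conditions. By \eqref{eq:slack} this exceeds the number of parameters.

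The map fails to be an immersion only if the zero set has a tangent vector $\dot y\ne0$ with $\dot y(t)\in y(\R^k)$ for some $t\ne0$. Let $\dot y^\perp$ be the part of $\dot y$ normal to $y(\R^k)$, and let $\sigma$ be the number of its nonzero columns. As $\dot y^\perp$ has rank less than $k$, the pairs $(y,\dot y)$ depend on at most $(k+\min(\sigma,k-1))d+O(1)$ parameters.

Let $\sigma\ge1$. Then $2^k-2^{k-\sigma}$ sets $S$ contain the index of a nonzero column. The derivatives $dF_S^g(\dot y)$ for these $S$ are independent on the functions that vanish on $y(S^{k-1})$, by the bump argument applied to normal derivatives of $g$. So there are $q'(D+2^k-2^{k-\sigma})$ independent conditions. If $\sigma=0$ and $\dot y_i\ne0$, then $dF^g_{\{i\}}(\dot y)$ is independent of all the $F^g_S(y)$, and there are $q'(D+1)$ conditions. In both cases the conditions outnumber the parameters.
\end{proof}

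\subsection{Proof of Theorem~\ref{thm:real}}
Split $\{1,\dots,q\}$ into a set $B$ of size $p$ and its complement $A$. Write $F_m=F^{g_m}$ and $F=(F_A,F_B)$. By Lemma~\ref{lem:generic} we may assume that $F$ and $F_A$ are transverse to $0$, with thin zero sets $Z\subseteq Z_A$.

By hypothesis, $Z/W$ is null-bordant in normal bordism. Lift a null-bordism to an equivariant map $K\to\St_d$, where $\dim K=s+1$ and $\partial K=Z$. The codimension of $Z$ in $Z_A$ is $pD>s$. So after a homotopy a closed collar $K_0$ of $Z$ is embedded in $Z_A$, and it is then thin. As $d$ is much larger than $s$, general position relative to $K_0$ makes all of $K$ a thin submanifold. Let $K_1$ be the closure of $K\setminus K_0$, and let $\mathcal Y$ be the compact set of frames whose span meets $\langle K_1\rangle$.

\smallskip\noindent\emph{Step 1: We make $F_A$ vanish on $K$ without changing $Z$.}
We treat the indices $m\in A$ one at a time. First perturb the other functions indexed by $A$ by small generic functions that vanish on $\langle K\rangle$. Perturb those indexed by $B$ by small generic functions that vanish on $\langle Z\rangle$. This does not change $F_A|_K$, and $Z$ remains the transverse zero set of $F$. We claim that now the $F_{m'}$ with $m'\ne m$ have no common zero in $\mathcal Y$.

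Consider the frames in $\mathcal Y$ with exactly $\sigma$ vectors in $\langle K\rangle$. For $\sigma<k$ they depend on at most $(k-\max(\sigma,1))d+O(\sqrt d)$ parameters. For each index in $A\setminus\{m\}$, the $2^k-2^\sigma$ components that involve a vector outside $\langle K\rangle$ vary freely. So \eqref{eq:slack} excludes a zero. For $\sigma=k$ there are at most $k(s+k)<p$ parameters. The unit sphere of such a frame is not contained in $\langle Z\rangle$, as it meets $\langle K_1\rangle$. So the component $S=\{1,\dots,k\}$ varies freely for each index in $B$. This proves the claim.

The map $F_m|_K$ is supported in $K_1$. By Lemma~\ref{lem:interp} we can cancel it by changing $g_m$ in a small neighborhood of $\langle K_1\rangle$. This changes $F_m$ only near $\mathcal Y$, where the other components have no common zero. Hence the zero set of $F$ and the germ of $F$ along it stay the same.

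\smallskip\noindent\emph{Step 2: We make $F_A$ a submersion along $K$.}
Perturb the functions indexed by $A$ once more, by small generic functions that vanish on $\langle K\rangle$. For $y\in K$ let $N_y\subseteq\R^d$ be the orthogonal complement of the columns of $y$ and of all $\dot y\in T_yK$. Then $\dim N_y\ge d-k(s+2)$, and $N_y$ is normal to $\langle K\rangle$ along $y(S^{k-1})$. So the derivatives of the perturbations in these directions can be prescribed freely on $y(S^{k-1})$.

The derivative of $F_S^g$ with respect to $y_i$, for $i\in S$, integrates such a derivative against $t_i/\prod_{i'\in S}t_{i'}$. These functionals are independent. Thus the derivative of $F_A$ on $N_y^k$ is a matrix whose entries vary freely in row $(m,S)$ and column block $i$ whenever $i\in S$.

Consider a linear relation among rows whose sets $S$ have a union of size $\sigma$. Together with $y$ it depends on at most $(q-p)(2^\sigma-1)+s+1$ parameters, and it imposes at least $\sigma(d-k(s+2))$ conditions. The second number is larger, by \eqref{eq:slack} for $\sigma<k$ and by the choice of $p$ for $\sigma=k$.

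\smallskip\noindent\emph{Step 3: We replace $F_B$.}
Near $K$ the new zero set $Z_A$ is a manifold that contains $K$. A last small generic perturbation makes $F_A$ transverse to $0$ everywhere, with thin zero set. By the implicit function theorem this only moves $Z$ and $K$ slightly.

On $Z_A$ the virtual bundles $U^{\oplus p}-TZ_A$ and $U^{\oplus q}-T\St_d$ agree, and our perturbations have changed the bundle data of $Z$ only by homotopies. So $K/W$ is a normal null-bordism, inside $Z_A/W$, of the zero set of the section $F_B$ of $U^{\oplus p}$. Since $\dim Z_A=s+pD\le2pD-3$, this bundle has a smooth nowhere zero section. By Lemma~\ref{lem:interp} we can choose the functions indexed by $B$ so that $F_B|_{Z_A}$ is this section. Then $F$ has no zero, and Lemma~\ref{lem:fourier} applies. \qed

\section{Proofs of the main results}\label{sec:end}

\subsection{Any number of hyperplanes}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
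For almost all $j$ the number $M=\lfloor j/2\rfloor$ is typical. Let $\lambda=\lambda_k(M)$ and $0<\varepsilon<1$. For large $j$, Theorems~\ref{thm:vanish}, \ref{thm:real} and~\ref{thm:upper} give
\begin{align*}
2\kappa\big(M+(1-\varepsilon)\lambda\big)-2&\le\Delta(2M-1,k)\le\Delta(j,k)\\
&\le\Delta(2M+2,k)\le2\kappa(M+\lambda)+O\big((\log\log j)^2\big).
\end{align*}
The set of typical $M$ does not depend on $\varepsilon$, and $\lambda$ has order $\log j$ by Theorem~\ref{thm:typical}(1).
\end{proof}

\subsection{Two and three hyperplanes}
\begin{proof}[Proof of Theorem~\ref{thm:23}]
By Theorem~\ref{thm:main} and \eqref{eq:lambda}, it suffices to show that $\Phi_{1/4}(M)/\log M$ tends to $\frac12$ for $k=2$ and to $1$ for $k=3$, along a set of density one.

Replace the $\ell_S$ with $|S|\ge2$ by other integer forms with the same reductions modulo $2$. Each new $I(\alpha)$ expands into terms $2^lI(\alpha')$ with $\|\alpha'-\alpha\|\le2l$, and conversely. So $\Phi_{1/4}$ does not change. Lemma~\ref{lem:move} holds for the new forms with the same proof.

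By that lemma, the proportion of $M\le X$ for which a minimizer has $r\le\rho<r+1$ is at most $Cr(2^{-cr}+1/X)$, for $r\ge C$. By \eqref{eq:Phi} only $r\le C\log X$ occurs. So if $R$ is a large constant, then $\rho\le R$ outside a set of arbitrarily small upper density.

Let $k=3$. We use the polynomial
\[
\widetilde P=x_1x_2x_3\,(x_1+x_2+x_3)\prod_{i<i'}(x_i-x_{i'})
\]
and $N=\lfloor(M-R)/6\rfloor$. Let $c(N)$ be the coefficient of $(x_1x_2x_3)^{14N}$ in $\widetilde P^{6N}$. Clearly $\Phi_{1/4}(M)\le\nu(c(N))+O(R)$. If $\rho\le R$, then the minimizing $I(\alpha)$ is an integer combination of coefficients of $\widetilde P^{6N}$ at distance $O(R)$ from the center.

These coefficients are computed by Jack polynomials $\mathcal P_\mu$ in three variables with parameter $1/\beta$; see \cite[Sec.\,VI.10]{Mac}. They are orthogonal for
\[
\langle g,g'\rangle=\CT\Big(g(x)\,g'(x^{-1})\prod_{i\ne i'}(1-x_i/x_{i'})^\beta\Big),\qquad\langle1,1\rangle=\frac{(3\beta)!}{\beta!^3},
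\]
and satisfy $\mathcal P_{\mu+(1,1,1)}=x_1x_2x_3\mathcal P_\mu$. The quotients $\langle\mathcal P_\mu,\mathcal P_\mu\rangle/\langle1,1\rangle$ and the unitriangular transition to the monomial basis are rational in $\beta$. Moreover,
\[
(x_1+x_2+x_3)^n=\sum_{|\mu|=n}\frac{n!\;\mathcal P_\mu}{\prod_{\square\in\mu}\big(\mathrm{arm}(\square)+1+\beta\,\mathrm{leg}(\square)\big)} .
\]
Take $\beta=3N$ and $n=6N$. The term $\mu=(2N,2N,2N)$ gives
\[
c(N)=\pm\frac{(6N)!^2\,(9N)!}{(2N)!\,(5N)!\,(8N)!\,(3N)!^2}.
\]
The same formulas show that each coefficient at a fixed offset from the center is $c(N)$ times a fixed rational function of $N$. For almost all $N$ the finitely many denominators have valuation at most $\log\log N$. Hence $\Phi_{1/4}(M)=\nu(c(N))+o(\log M)$ outside a set of arbitrarily small upper density.

Let $\dig$ denote the binary digit sum. Legendre's formula gives
\[
\nu(c(N))=2\dig(N)+\dig(5N)-\dig(9N).
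\]
Almost all integers $n$ have $\dig(n)=(\frac12+o(1))\log n$, and hence so do almost all multiples of $5$ or of $9$. Thus $\nu(c(N))=(1+o(1))\log N$ for almost all $N$. Letting $R$ grow proves the case $k=3$.

For $k=2$ the same argument applies to $P^{2N}$ with $N=\lfloor(M-R)/2\rfloor$. Its coefficients are $\binom{2N}{N+i}$, and $\nu\binom{2N}{N}=\dig(N)=(\frac12+o(1))\log N$ for almost all $N$.
\end{proof}

\end{document}
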